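\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator*{\Res}{Res}

\title{Three of the Odd Zeta Values\\ from $\zeta(5)$ to $\zeta(25)$ Are Irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two of the numbers $\zeta(7),\zeta(9),\dots,\zeta(25)$ are, together with $1$, linearly independent over the rationals. Since $\zeta(5)$ is now known to be irrational, at least three of $\zeta(5),\zeta(7),\dots,\zeta(25)$ are irrational. The same argument shows that $1$, $\zeta(3)$, $\zeta(j)$ are linearly independent for some odd $j\le13$, and that for every odd $q\ge7$ one of $\zeta(q),\zeta(q+2),\dots,\zeta(2q+1)$ is irrational. The proof compares two estimates for an interpolation determinant. Both are in closed form, so the final comparison needs only a pocket calculator.
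\end{abstract}

\section{Introduction}\label{s1}

After the theorems of Ap\'ery \cite{Ap79} and of Ball and Rivoal \cite{BR01}, much of the work on odd zeta values has aimed at finding irrational numbers in short explicit lists. Zudilin found one among $\zeta(5),\dots,\zeta(11)$ in \cite{Zu01}, and gave an elementary proof for the list $\zeta(5),\dots,\zeta(25)$ in \cite{Zu18}. (All lists in this paper run over odd arguments.) Recently Fauzan \cite{Fa26} proved that $\zeta(5)$ itself is irrational. Davidson \cite{Da26} then found an irrational value in each of the ranges of arguments $[7,13]$, $[9,21]$ and $[15,41]$. These results give two irrational numbers in the list of \cite{Zu18}, and a third one if the list is extended to $\zeta(41)$. We prove the following.

\begin{theorem}
\begin{itemize}
\item[\rm(a)] The $\Q$-span of $1,\zeta(7),\zeta(9),\dots,\zeta(s)$ has dimension at least $3$ for $s=25$, and at least $4$ for $s=41$.
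\item[\rm(b)] The $\Q$-span of $1,\zeta(3),\zeta(5),\dots,\zeta(s)$ has dimension at least $3$ for $s=13$, and at least $4$ for $s=31$.
\item[\rm(c)] For every odd $q\ge7$, at least one of $\zeta(q),\zeta(q+2),\dots,\zeta(2q+1)$ is irrational.
\end{itemize}
\end{theorem}

The statement in the title follows from (a) and the irrationality of $\zeta(5)$; the proof of the theorem itself uses no earlier irrationality result. Dimension $3$ in (b) was reached at $s=169$ in \cite{BR01}, at $s=139$ in \cite{FZ10}, and at $s=75$ through the computations in \cite{La24}. Part (c) also holds for $q=3$ and $q=5$, by \cite{Ap79,Zu01}.

We fix an odd $q\ge3$ and integers $\delta\ge q-1$, $a\ge2$, $m\ge0$ such that $s=\delta+a-2$ is odd. Put
\[
U=2(\delta-q+3),\qquad W=\delta+(m+1)a,\qquad \Lambda=W/U,
\]
and suppose that $1\le\Lambda<a$. The hypothesis to be refuted is
\begin{equation}\label{hyp}
\zeta(q),\zeta(q+2),\dots,\zeta(s)\in\Q+\Q\theta_1+\dots+\Q\theta_m,
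\end{equation}
where $1,\theta_1,\dots,\theta_m$ are real numbers linearly independent over $\Q$. We work with the $U-1$ functions
\begin{equation}\label{deff}
f_{k,\eta}(x)=-\frac1{x^k}+\sum_{t=1}^\infty\left(\frac{\eta^t}{(x-t)^k}-\frac{\eta^t}{(x+t)^k}\right),
\end{equation}
where either $q-1\le k\le\delta$ and $\eta=\pm1$, or $k=q-2$ and $\eta=1$. In the last case we add $2/t^k$ to the $t$th term of the series.

Our plan is to ask a combination of $1$ and these functions, with coefficients in $\Q[x]$, to vanish to order $a$ at the \emph{nodes} $1,2,\dots,n$. Under \eqref{hyp} this costs at most $W$ rational linear conditions per node. From the linear system we extract a non-zero determinant $\Delta_n\in\Q$. Its $p$-adic valuations bound it from below, and the residue theorem bounds it from above.

Several ideas here are borrowed. The symmetry that removes even zeta values is that of \cite{BR01}, and the use of both signs $\eta$ is a form of the twist by half from \cite{Zu18}. Fischler \cite{Fi21} used non-explicit constructions with many derivatives and a Shidlovsky-type lemma to obtain asymptotic bounds for the dimension. Estimating a determinant through residue classes of nodes comes from the treatment of Hankel determinants in \cite{Fa26}; see also \cite{La26}. Non-vanishing arguments based on the shift $x\mapsto x+1$ appear in \cite{Da26,FLSZ26}, and \cite{FLSZ26} also takes analytic advantage of the summation being over a discrete set.

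Section~\ref{s2} constructs $\Delta_n$ and proves the lower bound, Section~\ref{s3} proves the upper bound, and Section~\ref{s4} compares them. Implied constants may depend on the fixed parameters and on the relations in \eqref{hyp}, but not on $n$ or on a prime $p$.

\section{Arithmetic ingredients}\label{s2}

We write $v_p$ for the $p$-adic valuation, $d_N=\operatorname{lcm}(1,\dots,N)$, and
\[
V_n=\prod_{1\le t<t'\le n}(t'-t)=\prod_{i<n}i!.
\]

The principal part of $f_{k,\eta}$ at an integer $t$ is $\eta^t(x-t)^{-k}$ if $t\ge1$, and $-\eta^t(x-t)^{-k}$ if $t\le0$. By looking at the poles of highest order, separately at even and at odd integers, we see that $1$ and the functions \eqref{deff} are linearly independent over $\Q(x)$.

\begin{lemma}\label{l1}
The function $f=f_{k,\eta}$ satisfies $f(x+1)=\eta\bigl(f(x)+2x^{-k}\bigr)$. For an integer $t\ge1$,
\begin{equation}\label{expan}
\eta^tf(t+\eps)=\frac1{\eps^k}+2\sum_{l=1}^{t-1}\frac{\eta^l}{(l+\eps)^k}+\sum_{i\ge0}\gamma_i\eps^i,
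\end{equation}
where $\gamma_i$ does not depend on $t$. It is a rational multiple of $\zeta(k+i)$ if $k+i$ is odd and at least $q$, and it is zero otherwise.
\end{lemma}

\begin{proof}
The functional equation follows by shifting the index in \eqref{deff}. Iterating it gives \eqref{expan}, where $\gamma_i$ are the Taylor coefficients at $0$ of the series in \eqref{deff}:
\[
\gamma_i=\bigl((-1)^k-(-1)^i\bigr)\binom{k+i-1}{i}\sum_{t\ge1}\frac{\eta^t}{t^{k+i}}.
\]
The one exception is $k=q-2$, $i=0$, where the added terms make $\gamma_0=0$. Finally, $\sum_{t\ge1}(-1)^tt^{-j}=(2^{1-j}-1)\zeta(j)$.
\end{proof}

Let $\cF$ be the $\Q$-span of the functions \eqref{deff}. Call a subspace $\cB\subset\cF$ \emph{admissible} if it is stable under the involution $f_{k,\eta}\mapsto\eta f_{k,\eta}$, and put $u=u(\cB)=1+\dim\cB$. Such a space has a basis $f_1,\dots,f_{u-1}$ in which each $f_j$ involves a single sign $\eta_j$, and functions with the same sign have different pole orders $k_j$. We add $f_0=1$ and $k_0=0$. Then $k_0,\dots,k_{u-1}$ is a sublist of the list of $U$ numbers
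\begin{equation}\label{list}
0,\ q-2,\ q-1,\ q-1,\ q,\ q,\ \dots,\ \delta,\ \delta.
\end{equation}
Let $M(\cB)$ be the free $\Q[x]$-module of functions
\[
\varphi=\sum_{j=0}^{u-1}P_jf_j,\qquad P_j\in\Q[x],
\]
and put $\deg\varphi=\max_j\deg P_j$.

Fix a node $t$. By Lemma~\ref{l1} and \eqref{hyp}, the coefficient of $\eps^e$ in $\varphi(t+\eps)$ is rational for $e<0$ and lies in $\Q+\Q\theta_1+\dots+\Q\theta_m$ for $0\le e<a$. Hence $\varphi$ vanishes to order at least $a$ at $t$ exactly when the following $\Q$-linear forms, which we call \emph{rows}, vanish on it:
\begin{itemize}
\item the \emph{polar rows}, which are the coefficients of $\eps^e$ for $-\delta'\le e<0$, where $\delta'=\max_jk_j$;
\item the \emph{main rows}, which are the coordinates along $1$ of the coefficients of $\eps^e$ for $0\le e<a$;
\item the \emph{$\theta$-rows}, which are the coordinates of the same coefficients along $\theta_1,\dots,\theta_m$.
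\end{itemize}
The polar rows and the $\theta$-rows are called \emph{auxiliary}. They have the shape
\begin{equation}\label{aux}
\varphi\mapsto\sum_{j=1}^{u-1}\eta_j^t\sum_{i<a+\delta}b_{j,i}P_j^{(i)}(t),
\end{equation}
with $b_{j,i}\in\Q$ independent of $t$. The polar rows are linearly independent. We discard redundant $\theta$-rows, the same ones at every node, so as to keep a basis of the space spanned by the auxiliary rows. The main rows are independent modulo this space, because only they involve $P_0$. Let $w=w(\cB)\le W$ be the number of rows that remain at a node.

The conditions at one node define a submodule of codimension $w$ over $\Q$ which contains $(x-t)^{a+\delta}M(\cB)$. By the Chinese remainder theorem, the submodule $M_n(\cB)$ defined by the conditions at all $n$ nodes has codimension $wn$.

From now on $\cB$ is an admissible space that \emph{minimises} $\lambda=w/u$. Comparison with $\cF$ gives $\lambda\le\Lambda<a$, so that $2\le u\le U$.

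\begin{lemma}\label{l2}
There is an integer $L=\lambda n+O(1)$ such that the $wn$ rows are linearly independent on the elements of $M(\cB)$ of degree less than $L$.
\end{lemma}

\begin{proof}
We first show that every non-zero $\varphi\in M_n(\cB)$ has degree at least $\lambda n-O(1)$. Let $\mathcal N$ be the $\Q(x)$-span of the shifts $\varphi(x+i)$, $i\ge0$, and let $u'\le u$ be its dimension. The first $u'$ shifts form a basis of $\mathcal N$.

Modulo $\Q(x)$, the shift by $2$ acts only on the coefficients of the functions \eqref{deff}. It therefore fixes the reduced echelon basis of the image of $\mathcal N$ in $\Q(x)\otimes\cF$. Periodic rational functions are constant, so this image is $\Q(x)\otimes\cB'$ for a subspace $\cB'\subset\cB$. Stability under the shift by $1$ shows that $\cB'$ is admissible.

Suppose that $1\notin\mathcal N$. Then $\cB'\ne0$, and $\mathcal N$ contains a function $g=f+R$, where $R\in\Q(x)$ and $f\in\cB'\setminus\{0\}$ involves a single sign. The difference $g(x+2)-g(x)$ lies in $\mathcal N\cap\Q(x)=0$. This is impossible, since for large $t$ the principal parts of $g$ at $2t$ and $-2t$ are non-zero and opposite. Thus $\mathcal N=\Q(x)M(\cB')$ and $u'=u(\cB')$.

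Put $\Pi(x)=\prod_{i=0}^u(x+i)^\delta$. The functions $\Pi(x)\varphi(x+i)$, $0\le i<u'$, belong to $M_{n-u}(\cB')$. The codimension in $M(\cB')$ of the submodule they generate is the degree of the determinant of their coefficients. Hence
\[
u'(\deg\varphi+\deg\Pi)\ge w(\cB')(n-u)\ge\lambda u'(n-u),
\]
by the minimality of $\lambda$. This is the claimed bound.

By row reduction over $\Q[x]$, the module $M_n(\cB)$ has a basis whose vectors of leading coefficients are linearly independent. The degrees $e_1,\dots,e_u$ of its elements sum to the codimension $wn=u\lambda n$. Each is at least $\lambda n-O(1)$, so each equals $\lambda n+O(1)$. Take $L=\max_ie_i$. The elements of $M_n(\cB)$ of degree less than $L$ form a space of dimension $\sum_i(L-e_i)=uL-wn$, as required.
\end{proof}

Evaluate the $wn$ rows on the \emph{columns} $x^i$ for $0\le i<L+2$, and $x^if_j$ for $0\le i<L$, $1\le j<u$. Call the resulting matrix $\mathcal M$. For large $n$ we have $L+2\le an$, so the columns $x^i$ are independent by Hermite interpolation. By Lemma~\ref{l2} we can choose a \emph{non-zero} maximal minor $\Delta_n\in\Q$ of $\mathcal M$ that contains all of them. Note that every maximal minor omits only $O(1)$ columns.

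Give a polar or main row attached to $\eps^e$ the \emph{weight} $e$, and a $\theta$-row attached to $\eps^e$ the weight $e-q$. Put
\[
\Theta=\frac{u\lambda^2}2=\frac{w\lambda}2,\qquad
A'=\lambda\sum_{j=0}^{u-1}k_j+\sum\Bigl(\text{weight}+\frac12\Bigr),\qquad
B'=\frac12\min_{y\in\mathbb R}\sum_{j=0}^{u-1}(k_j-y)^2,
\]
where the second sum in $A'$ runs over the $w$ rows at one node. Also put $\kappa(\ell)=\lfloor(\ell-1)^2/4\rfloor$.

\begin{lemma}\label{l3}
Let $p$ be a sufficiently large prime with $p^2>n$. Suppose that a residue class $c\bmod p$ contains $\ell$ nodes, and consider the block of $w\ell$ rows of $\mathcal M$ at these nodes. Every maximal minor of the block has valuation at least
\[
\max\bigl\{(w-a)\kappa(\ell),\ \Theta\ell^2-A'\ell-B'\bigr\}.
\]
\end{lemma}

\begin{proof}
We take $p$ odd and prime to the denominators of the finitely many fixed rational numbers involved.

Let $\pi_j(\eps)$ be the principal part of $f_j(2+\eps)$. By \eqref{expan}, the only contributions to a main row at $t$ that may fail to be $p$-integral come from the terms with $p\mid l$. For such an $l$, the number $t'=t-l$ is a node in the same class, and the contribution to $\varphi(x)$ is
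\[
2\sum_{j\ge1}\eta_j^{t'}P_j(x)\pi_j(x-t').
\]
This is twice the principal part of $\varphi$ at $t'$ plus a polynomial, and the polynomial is $p$-integral when the $P_j$ are. So we can make all main rows of the block $p$-integral by subtracting rational multiples of its polar rows. This does not change its maximal minors.

On nodes of a fixed parity, the entries of a given auxiliary row \eqref{aux} are polynomials in $t$ with $p$-integral coefficients. Passing to divided differences extracts the product of the differences of these nodes and leaves $p$-integral rows. The nodes in the class alternate in parity, so $\kappa(\ell)$ pairs of them have equal parity. There are $w-a$ auxiliary rows per node, and the first bound follows.

For the second bound we return to the original rows and replace $x^i$ by $(x-c)^i$ in the columns. This change is unimodular, so it suffices to bound the new minors. Since $v_p(l)\le1$ in \eqref{expan}, the coordinate along $1$ of the coefficient of $\eps^e$ in $f_j(t+\eps)$ has valuation at least $-k_j-e$. Its other coordinates are $p$-integral and vanish for $e<q-k_j$. The coefficient of $\eps^e$ in $(t-c+\eps)^i$ has valuation at least $i-e$. Therefore every entry in the column $(x-c)^if_j$ has valuation at least $i-k_j$ minus the weight of its row.

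Suppose that a minor uses $T_j$ columns belonging to $f_j$, so that $\sum_jT_j=w\ell=u\lambda\ell$. Their exponents $i$ sum to at least $T_j(T_j-1)/2$, and the valuation of the minor is at least
\[
\sum_j\Bigl(\frac{T_j^2}2-k_jT_j\Bigr)-\ell\sum\Bigl(\text{weight}+\frac12\Bigr).
\]
Write $T_j=\lambda\ell+z_j$ with $\sum_jz_j=0$. For any real $y$, this expression equals
\[
\Theta\ell^2-A'\ell+\sum_j\Bigl(\frac{z_j^2}2-(k_j-y)z_j\Bigr),
\]
and the last sum is at least $-\frac12\sum_j(k_j-y)^2$.
\end{proof}

We use the first bound for $\ell\le r$ and the second for $\ell>r$, where $r\ge4$ is a fixed integer. Define
\[
c_1=\sum_{\ell=2}^r\frac1{\ell+1}-c_3,\qquad
c_2=\sum_{\ell=2}^r\frac{\kappa(\ell)}{\ell^3-\ell},\qquad
c_3=\frac{2r+1}{2r(r+1)},\qquad c_4=\frac1{2r(r+1)}.
\]
With $k$ running through the list \eqref{list}, put
\begin{gather}
A=\Lambda\sum_kk+\frac{a^2-\delta^2+ma(a-2q)}2,\qquad
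B=\frac12\min_{y\in\mathbb R}\sum_k(k-y)^2,\nonumber\\
C=c_1\frac{W\Lambda}2-c_2(W-a)+c_3A+c_4B.\label{defC}
\end{gather}

\begin{lemma}\label{l4}
If $m\ge1$, assume that
\begin{equation}\label{side}
c_1\Lambda/2\ge c_2+c_3\bigl(q-\tfrac12\bigr).
\end{equation}
Then $\log|\Delta_n|\ge2\Theta\log V_n-Cn^2-o(n^2)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
We have $\log|\Delta_n|=\sum_pv_p(\Delta_n)\log p$. Fix a small $\tau>0$ and put $N=\max(n,L+2)$.

For $p\le\tau n$, make the unimodular change from $x^i$ to $i!\binom xi$ in the columns of $\mathcal M$, and take out the factors $i!$. The $l$th derivative of $\binom xi$ at $t$ is the coefficient of $z^i$ in $(1+z)^t\log^l(1+z)$, so it lies in $d_N^{-l}\mathbb Z$. By \eqref{expan}, the remaining entries become integers after multiplication by a fixed integer and a fixed power of $d_N$. A maximal minor omits $O(1)$ columns, and Legendre's formula gives $v_p(i!)=i/(p-1)+O(v_p(d_N))$. Hence
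\[
v_p(\Delta_n)\ge\frac{u\lambda^2n^2}{2(p-1)}-O\bigl(nv_p(d_N)\bigr)=2\Theta v_p(V_n)-O\bigl(nv_p(d_N)\bigr).
\]
After multiplication by $\log p$ and summation, these errors total $O(\tau n^2)+o(n^2)$.

For $p>\tau n$ and $n$ large, expand $\Delta_n$ by Laplace's rule along the blocks of Lemma~\ref{l3}. Since $v_p(V_n)$ is the sum of $\binom\ell2$ over the residue classes, we get
\[
v_p(\Delta_n)\ge2\Theta v_p(V_n)-\sum_{\text{classes}}F(\ell),\qquad
F(\ell)=\begin{cases}\Theta\ell(\ell-1)-(w-a)\kappa(\ell)&\text{if }\ell\le r,\\ (A'-\Theta)\ell+B'&\text{if }\ell>r.\end{cases}
\]
Extend $F$ linearly between consecutive integers. Every class contains $\lfloor n/p\rfloor$ or $\lceil n/p\rceil$ nodes, so the sum over the classes is $pF(n/p)$. It vanishes for $p>n$. By the prime number theorem,
\[
\lim_{n\to\infty}\frac1{n^2}\sum_{\tau n<p\le n}pF(n/p)\log p=\int_1^{1/\tau}\frac{F(z)}{z^3}\,\dd z.
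\]
We have $\int_{\ell-1}^{\ell+1}(1-|z-\ell|)z^{-3}\,\dd z=1/(\ell^3-\ell)$ for $\ell\ge2$. Letting $\tau\to0$, we obtain the inequality of the lemma with $C$ replaced by
\[
C'=\sum_{\ell\ge2}\frac{F(\ell)}{\ell^3-\ell}=c_1\Theta-c_2(w-a)+c_3A'+c_4B'.
\]

It remains to check that $C'\le C$. Clearly $\Theta\le w\Lambda/2$ and $B'\le B$. The polar and main rows contribute $(a^2-\delta'^2)/2$ to $A'$. The orders $\delta'+1,\dots,\delta$ are absent from the $k_j$, and $\Lambda\ge1$, so
\[
\lambda\sum_jk_j-\frac{\delta'^2}2\le\Lambda\sum_kk-\frac{\delta^2}2.
\]
All $ma$ of the $\theta$-rows would contribute $ma(a-2q)/2$. At most $W-w$ of them were discarded, and each discarded term is at least $\frac12-q$. Thus $A'\le A+(W-w)(q-\frac12)$, and
\[
C'\le C-(W-w)\bigl(c_1\Lambda/2-c_2-c_3(q-\tfrac12)\bigr).
\]
For $m\ge1$ we conclude by \eqref{side}. For $m=0$ there are no $\theta$-rows, so $A'\le A$, and it is enough to note that $c_2\le(c_1+c_3)/4\le c_1/2$ for $r\ge4$.
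\end{proof}

\section{Asymptotic behaviour}\label{s3}

For a real, compactly supported step function $\sigma$ with integral zero, consider the logarithmic energy
\[
E(\sigma)=-\iint\log|x-y|\,\sigma(x)\sigma(y)\,\dd x\,\dd y
=\int_0^\infty\biggl|\int\sigma(x)e^{\mathrm i\xi x}\,\dd x\biggr|^2\frac{\dd\xi}\xi.
\]
The second expression is classical. It shows that $E$ is a non-negative quadratic form, and that $E$ does not increase when $\sigma$ is replaced by its even part.

\begin{lemma}\label{l5}
Suppose that such a function satisfies $\sigma\ge h>0$ on an interval of length $n$, and $\sigma\ge-\delta$ everywhere. Then
\[
E(\sigma)\ge-n^2(h+\delta)^2\log\sin\frac{\pi\delta}{2(h+\delta)}.
\]
\end{lemma}

\begin{proof}
After translating and rescaling, we may assume that the interval is $[-1,1]$, so $n=2$. We may also assume that $\sigma$ is even. For bounded $x,y$ and $R\to\infty$,
\[
\int_{\max(|x|,|y|)}^R\frac{\rho\,\dd\rho}{\sqrt{(\rho^2-x^2)(\rho^2-y^2)}}=\log(2R)-\frac12\log|x^2-y^2|+o(1).
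\]
Integrating against $\sigma(x)\sigma(y)$ gives
\[
E(\sigma)=\int_0^\infty\rho J(\rho)^2\,\dd\rho,\qquad J(\rho)=\int_{-\rho}^\rho\frac{\sigma(x)\,\dd x}{\sqrt{\rho^2-x^2}}.
\]
Put $\alpha=h+\delta$ and $\beta=\pi\delta/(2\alpha)$. For $\rho\le1$ we have $J(\rho)\ge\pi h=2\alpha(\pi/2-\beta)$. For $1\le\rho\le1/\sin\beta$ we have $J(\rho)\ge2\alpha(\arcsin(1/\rho)-\beta)\ge0$. Substituting $\rho=1/\sin\psi$ and integrating by parts twice, we find
\[
\frac{E(\sigma)}{4\alpha^2}\ge\frac12\Bigl(\frac\pi2-\beta\Bigr)^2+\int_\beta^{\pi/2}(\psi-\beta)^2\frac{\cos\psi}{\sin^3\psi}\,\dd\psi=-\log\sin\beta.\qedhere
\]
\end{proof}

Now put
\begin{equation}\label{defG}
\alpha=a+\delta-\Lambda,\qquad \Gamma=-\frac{U\alpha^2}{2(U-1)}\log\sin\frac{\pi\delta}{2\alpha}.
\end{equation}

\begin{lemma}\label{l6}
We have $\log|\Delta_n|\le2\Theta\log V_n-\Gamma n^2+O(n\log n)$.
\end{lemma}

\begin{proof}
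We first move the main rows away from the nodes. By adding real combinations of auxiliary rows to them, we turn them into the actual coefficients of $\eps^e$ in $\varphi(t+\eps)$. Let $D(x)=\prod_{t=1}^n(x-t)^a$ and
\[
S_i(\varphi)=\sum_{t=1}^n\Res_{x=t}\frac{x^i\varphi(x)}{D(x)},\qquad 0\le i<an.
\]
Modulo the polar rows, these forms are combinations of the main rows. On $1,x,\dots,x^{an-1}$ the main rows give the confluent Vandermonde determinant $\pm V_n^{a^2}$. On the other hand, $S_i(x^l)$ is $0$ for $i+l<an-1$ and $1$ for $i+l=an-1$. So replacing the main rows by the $S_i$ divides $\Delta_n$ by $\pm V_n^{a^2}$. The same triangularity lets us strike out the $L+2$ columns $x^l$ together with the last $L+2$ rows $S_i$. Thus
\[
|\Delta_n|=V_n^{a^2}|\Delta_n^*|,
\]
where the rows of $\Delta_n^*$ are the auxiliary rows and the $S_i$ with $i<H=an-L-2$. For each $j\ge1$ it has $L_j=L-O(1)$ of the columns $x^lf_j$.

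At distance at least $\frac12$ from the integers we have $f_j(x)=O(\log(2+|x|))$. Also $x^{i+l}/D(x)=O(|x|^{-4})$ at infinity for $i<H$ and $l<L$. The residue theorem therefore gives, on the columns of $\Delta_n^*$, the absolutely convergent expansion
\[
S_i(\varphi)=-\sum_{t\in\mathbb Z\setminus[1,n]}\ \sum_{e=0}^{\delta-1}\ [\eps^e]\frac{(t+\eps)^i}{D(t+\eps)}\cdot[\eps^{-e-1}]\varphi(t+\eps),
\]
where brackets denote extraction of a coefficient. The last factor has the shape \eqref{aux}, up to sign. By the Cauchy--Binet formula, $\Delta_n^*=\sum\pm XY$, summed over sets of $H$ distinct pairs $(t_1,e_1),\dots,(t_H,e_H)$. Here $X$ is the determinant of the first factors, and $Y$ is formed from the last factors and the auxiliary rows. Let $\mu$ be the counting measure of $t_1,\dots,t_H$ and $\nu$ that of the nodes. Then $\mu$ has mass at most $\delta$ at each integer, and no mass at the nodes.

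Next we bound a single term. For finitely supported signed measures, put
\[
I(\sigma,\sigma')=\iint\log(1+|x-y|)\,\dd\sigma(x)\,\dd\sigma'(y),\qquad I(\sigma)=I(\sigma,\sigma),
\]
so that $I(\nu)=2\log V_n+O(n\log n)$. The number $X$ is a Taylor coefficient of $\prod_{i<l}(x_l-x_i)/\prod_iD(x_i)$ at $(t_1,\dots,t_H)$. We apply Cauchy's inequality on circles of radius $\frac12$. Since $\prod_{t=1}^n(1+|t_i-t|)/(|t_i-t|-\frac12)\le n^{O(1)}$, we get
\begin{equation}\label{bX}
V_n^{a^2}|X|\le\exp\bigl(\tfrac12I(\mu-a\nu)+O(n\log n)\bigr).
\end{equation}

Split each row of $Y$ into the terms of \eqref{aux}. This writes $Y$ as a sum of $e^{O(n)}$ determinants. A non-zero one assigns exactly $L_j$ rows to the polynomial $P_j$. Let $\mu_j$ be the counting measure of the points at which these rows are taken, so that $\sum_{j\ge1}\mu_j=\mu+(w-a)\nu$. Up to a factor of size at most $e^{O(n)}$, the determinant is a product over $j$ of Taylor coefficients of generalised Vandermonde determinants $\det(z_i^l)$, with $L_j$ exponents $l<L$. By the dual Jacobi--Trudi identity, the quotient of $\det(z_i^l)$ by the ordinary Vandermonde determinant is a determinant of size $L-L_j$ in the elementary symmetric functions of the $z_i$. Its absolute value is therefore at most $(L-L_j)!\prod_i(1+|z_i|)^{L-L_j}$. With $\omega(x)=\log(n+|x|)$, Cauchy's inequality yields
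\begin{equation}\label{bY}
|Y|\le\max_{(\mu_j)}\exp\biggl(\sum_{j\ge1}\Bigl(\tfrac12I(\mu_j)+(L-L_j)\int\omega\,\dd\mu_j\Bigr)+O(n\log n)\biggr).
\end{equation}

The measures $\sigma_j=\mu_j-(L_j/n)\nu$ have total mass zero, and their sum is $\sigma=\mu-(H/n)\nu$. Moreover $\mu-a\nu=\sigma-((L+2)/n)\nu$. Expand the quadratic forms in \eqref{bX} and \eqref{bY} accordingly. The terms in $I(\nu)$ add up to
\[
\frac{(L+2)^2+\sum_jL_j^2}{2n^2}\,I(\nu)=2\Theta\log V_n+O(n\log n).
\]
We have $\frac1n\sum_{t=1}^n\log(1+|x-t|)=\omega(x)+O(\log n)$ uniformly in real $x$. So the mixed terms add up to
\[
-\sum_{j\ge1}\frac{L+2-L_j}n\,I(\sigma_j,\nu)=-\sum_{j\ge1}(L+2-L_j)\int\omega\,\dd\mu_j+O(n\log n).
\]
Consequently, for the choice of $(\mu_j)$ that attains the maximum,
\begin{equation}\label{term}
V_n^{a^2}|XY|\le V_n^{2\Theta}\exp\biggl(\frac12I(\sigma)+\frac12\sum_{j\ge1}I(\sigma_j)+O(n\log n)\biggr)\prod_{i=1}^H\frac1{(n+|t_i|)^2}.
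\end{equation}

Finally, spread the mass at each integer $t$ uniformly over $[t-\frac12,t+\frac12]$, obtaining step functions $\tilde\sigma$ and $\tilde\sigma_j$. The mean of $\log|x-y|$ over two such intervals is $\log(1+|t-t'|)+O(1/(1+|t-t'|))$. Our measures have bounded masses on $O(n)$ integers, so $I(\sigma)=-E(\tilde\sigma)+O(n\log n)$, and likewise for each $\sigma_j$. Convexity gives $\sum_jE(\tilde\sigma_j)\ge E(\tilde\sigma)/(u-1)$. The function $-\tilde\sigma$ is at least $-\delta$ everywhere, and it equals $H/n\ge a-\Lambda-O(1/n)$ on $[\frac12,n+\frac12]$. By Lemma~\ref{l5} and $u\le U$,
\[
\frac12I(\sigma)+\frac12\sum_{j\ge1}I(\sigma_j)\le-\frac u{2(u-1)}E(\tilde\sigma)+O(n\log n)\le-\Gamma n^2+O(n\log n).
\]
All these estimates are uniform in the pairs $(t_i,e_i)$. The sum of the last product in \eqref{term} over all sets of pairs is at most $\bigl(\delta\sum_{t\in\mathbb Z}(n+|t|)^{-2}\bigr)^H$, which is less than $1$ for large $n$.
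\end{proof}

\section{Conclusion}\label{s4}

Lemmas~\ref{l4} and~\ref{l6} contradict each other for large $n$ when $\Gamma>C$. We have thus proved the following criterion: \emph{if $\Gamma>C$, and \eqref{side} holds in the case $m\ge1$, then the $\Q$-span of $1,\zeta(q),\zeta(q+2),\dots,\zeta(s)$ has dimension at least $m+2$.}

We use three values of $r$, with the following constants.
\[
\begin{array}{c|cccc}
r&c_1&c_2&c_3&c_4\\\hline
4&67/120&3/40&9/40&1/40\\
8&1.210912\ldots&3/16&17/144&1/144\\
12&1.600005\ldots&0.266346\ldots&25/312&1/312
\end{array}
\]
Substitution in \eqref{defC} and \eqref{defG} gives the next table, where $A$ and $B$ are rounded to two decimals.
\[
\begin{array}{ccc|ccc|ccrr|rr}
q&s&m&\delta&a&r&U&W&A&B&C<&\Gamma>\\\hline
7&25&1&12&15&8&16&42&391.88&71.22&108.5&113.6\\
7&41&2&19&24&12&30&91&1424.33&327.08&318.2&319.5\\
3&13&1&5&10&4&10&25&130.00&12.45&45.9&46.1\\
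3&31&2&12&21&8&24&75&947.88&148.98&244.8&245.7\\\hline
7&15&0&8&9&8&8&17&108.38&23.44&33.4&36.7\\
9&19&0&11&10&8&10&21&163.80&46.05&44.3&46.2\\
11&23&0&14&11&12&12&25&231.25&77.13&56.8&57.2\\
13&27&0&17&12&12&14&29&310.71&117.18&68.9&69.5\\
15&31&0&20&13&12&16&33&402.19&166.72&81.9&83.1
\end{array}
\]
In the first four lines, the left side of \eqref{side} exceeds $1.58$, $2.42$, $0.69$, $1.89$, and the right side is below $0.96$, $0.79$, $0.64$, $0.49$, respectively. This proves parts (a) and (b) of the theorem, and part (c) for $q\le15$.

For $q\ge17$ we continue the pattern of the last five lines. Take $m=0$, $\delta=(3q-5)/2$ and $a=(q+11)/2$. Then $s=2q+1$, $U=q+1\ge18$, and
\[
W=2U+1,\qquad \delta=\frac{3U}2-4,\qquad
A=(2U+1)\Bigl(\frac{3U}4+\frac3U\Bigr),\qquad B\le\frac{25U^2}{32}+\frac{U^3}{96}.
\]
The bound for $B$ comes from taking $y$ to be the midpoint of $[q-2,\delta]$. Put $h=a-\Lambda=U/2+3-1/U$ and $x=\pi h/(2\alpha)$. Then $h^2\ge U^2/4+3U+7.6$ and $x\ge\frac\pi8(1+6/U)$. The sine in \eqref{defG} equals $\cos x$, and $-\log\cos x\ge x^2/2+x^4/12$. Hence
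\[
\Gamma\ge\frac{\pi^2h^2}{16}\Bigl(1+\frac1U\Bigr)\Bigl(1+\frac{x^2}6\Bigr)\ge0.1581U^2+2.103U+7.27.
\]
For $18\le U\le500$ we take $r=12$ and obtain
\[
C\le0.1227U^2+2.861U+4.81+\frac{U^3}{29952}.
\]
The difference of the two bounds is positive at $U=18$ and increases on $[18,500]$. For $U>500$ we take $r=U$. Then $c_1\le\log U$, $c_3\le1/U$ and $c_4\le1/(2U^2)$, so that $C\le3U\log U<0.15U^2<\Gamma$. This completes the proof of the theorem.

One expects, of course, that $1$ and all the odd zeta values are linearly independent. The first cases of this beyond the present results are the irrationality of $\zeta(7)$ and the independence of $1$, $\zeta(3)$, $\zeta(5)$. We have not been able to prove either. The gain $\Gamma$ grows roughly like $(a-\Lambda)^2$, and lists as short as these allow only a very small order of vanishing $a$.

\end{document}
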